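\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lj}{lj}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\title[Local--global principles for wild extensions]{Local--global principles for wildly ramified extensions of arbitrary nilpotency class}
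\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two quantitative local--global principles for extensions of a global function field of characteristic $p$ whose Galois group is any finite $p$-group. The completions may be prescribed up to isomorphism of local fields, so the principles apply to the discriminant, to the last jump, and to every other intrinsic invariant. The first concerns deep ramification at given places. It has a power-saving error term, and it extends to embedding problems whose kernel is a $p$-group. The second allows shallow ramification and holds on average over the ramified places. Under a growth condition on local counts, we deduce an asymptotic formula of Malle type with an explicit leading constant. There is no restriction on $p$, on the field of constants, or on the genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
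\tableofcontents

\section{Introduction}

Throughout, $F$ is a global function field of characteristic $p$ with field of constants $\F_q$. We write $\Gamma_K$ for the absolute Galois group of a field $K$. For each place $P$ of $F$, we fix an embedding of $\Gamma_P:=\Gamma_{F_P}$ into $\Gamma_F$.

\subsection{Context}

The Malle--Bhargava principle predicts that the number of extensions of a global field with Galois group $G$ is governed by a product of local masses. Over $\F_q(T)$, with $q$ large and prime to $|G|$, this is now well understood through the topology of Hurwitz spaces \cite{EVW,LL,San}.

Much less is known when $p$ divides $|G|$. Abelian $p$-groups are treated in \cite{Lag,Pot,Gun,DY2}. For $p$-groups of nilpotency class $2$ over $\F_q(T)$, Gundlach and Seguin \cite{GS1,GS2} proved an exact local--global principle for one particular invariant, the last jump, and deduced asymptotics for several families of groups. In \cite{GS2}, they also treat all $p$-groups when only one place ramifies and its degree is prime to $p$. They show that the exact principle fails for the discriminant, and they suggest that a statistical version should hold in general. Darda and Yasuda \cite{DY1} have conjectured the order of growth of wild counting functions. As noted in \cite{LS}, there has been no prediction for the leading constant.

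We prove approximate local--global principles for all $p$-groups, all intrinsic invariants and all base fields $F$, and we use them to compute this constant.

\subsection{Local conditions}\label{ss:local}

Let $K=\kappa(\!(t)\!)$ be a local field and $G$ a finite group. The \emph{last jump} of $x\in\Hom(\Gamma_K,G)$ is
\[
\lj(x):=\inf\{v\ge0\mid x(\Gamma_K^v)=1\},
\]
in the upper numbering. For a family $x=(x_P)_P$ of local homomorphisms, we put $\lj(x):=\sum_P\deg P\cdot\lj(x_P)$.

Let $\cA_K$ be the profinite group of those automorphisms of $K^\sep$ which restrict to a continuous $\kappa$-automorphism of $K$. It acts on $\Hom(\Gamma_K,G)$ by $(\alpha x)(\gamma):=x(\alpha^{-1}\gamma\alpha)$. This action preserves the groups $x(\Gamma_K^v)$, so its orbits are finite. We write $\cA_P:=\cA_{F_P}$, and $\cA_P(\psi)$ for the stabilizer of a homomorphism $\psi|_{\Gamma_P}$.

Put $K_d:=\F_{q^d}(\!(t)\!)$. A \emph{chart} at a place $P$ of degree $d$ is an $\F_q$-isomorphism of valued fields $\iota:F_P^\sep\to K_d^\sep$ mapping $F_P$ onto $K_d$. It transports $y\in\Hom(\Gamma_{K_d},G)$ to $\iota^*y\in\Hom(\Gamma_P,G)$. Let $X_P(y)$ be the set of all $G$-conjugates of all the $\iota^*y$. Thus $X_P(y)$ describes the $G$-extensions of $F_P$ which become isomorphic to $y$ under some identification of the base fields. Its \emph{mass} $\mu(y):=|X_P(y)|/|G|$ does not depend on $P$.

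\subsection{Main results}

The first theorem concerns deep ramification at given places. The case of a $p$-group is $N=G$.

\begin{theorem}[cf.\ Proposition~\ref{prop:deep}]\label{thm:deep}
Let $G$ be a finite group, $N\ne1$ a normal $p$-subgroup, and $\psi_0:\Gamma_F\to G/N$ a surjection. There is a constant $C$ with the following property. Let $S\neq\emptyset$ be a finite set of places outside which $\psi_0$ is unramified. For $P\in S$, let $X_P\subseteq\Hom(\Gamma_P,G)$ be a finite set of lifts of $\psi_0|_{\Gamma_P}$, stable under $\cA_P(\psi_0)$ and under conjugation by $N$. Let $m\ge C\deg S$, and assume that $\lj(x\bmod N_0)\ge m$ for all $x\in\prod_PX_P$ and all normal subgroups $N_0\subsetneq N$ of $G$. Then
\[
\frac1{|N|}\left|\left\{\text{lifts }\varphi:\Gamma_F\to G\text{ of }\psi_0\ \middle|\ \begin{matrix}\varphi\text{ is unramified outside }S\\ \varphi|_{\Gamma_P}\in X_P\text{ for }P\in S\end{matrix}\right\}\right|
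=\bigl(1+O(q^{-m/C})\bigr)\prod_{P\in S}\frac{|X_P|}{|N|}.
\]
\end{theorem}

For a $p$-group, the hypothesis says that every quotient of order $p$ has Swan conductor at least $m$. For $G=\Z/p\Z$, a condition of the form $m\geq C\deg S$ is what one needs in order to apply the Riemann--Roch theorem. In particular, sufficiently ramified local $G$-extensions are, up to automorphisms of the local fields, the completions of a global extension with no auxiliary ramification.

The second theorem imposes no lower bound on the jumps.

\begin{theorem}[cf.\ Proposition~\ref{prop:many}]\label{thm:many}
Let $G\neq1$ be a finite $p$-group. There is a constant $C$ with the following property. Let $y_i\in\Hom(\Gamma_{K_{d_i}},G)$ for $1\le i\le k$, with all $d_i\ge m$, and put $D:=\sum_id_i(1+\lj(y_i))$. Assume that, for every nontrivial character $\chi:G\to\F_p$, at least $C$ of the $\chi\circ y_i$ are ramified. Then, on average over tuples of distinct places $P_i$ of degrees $d_i$,
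\[
\frac1{|G|}\left|\left\{\varphi:\Gamma_F\to G\ \middle|\ \begin{matrix}\varphi\text{ is unramified outside }P_1,\dots,P_k\\ \varphi|_{\Gamma_{P_i}}\in X_{P_i}(y_i)\text{ for all }i\end{matrix}\right\}\right|
=\Bigl(1+O\bigl(C^k(Dq^{-m})^{1/C}\bigr)\Bigr)\prod_{i=1}^k\mu(y_i).
\]
\end{theorem}

We now turn to asymptotics, for a $p$-group $G\ne1$. The \emph{type} of a local homomorphism $x$ is the conjugacy class of the filtration $(x(\Gamma^v))_{v\ge0}$. A \emph{height} is a function $h$ from types to $\Z_{\ge0}\cup\{\infty\}$ which vanishes exactly on the trivial type, is finite on some other type, and satisfies $\lj=O(h)$. Examples are $|G|\cdot\lj$ and the discriminant exponent in any faithful permutation representation. We put $h(\varphi):=\sum_P\deg P\cdot h(\varphi|_{\Gamma_P})$.

The homomorphisms $\Gamma_{\overline\F_q(\!(t)\!)}\to G$ of type $\tau$ form a constructible set $Y_\tau$ over $\F_q$, on which $G$ acts by conjugation (see \S\ref{ss:masses}). Following \cite{DY1}, let
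\[
a:=\sup_{\tau\neq1}\frac{\dim Y_\tau+1}{h(\tau)}.
\]
We need to know that the local counts grow more slowly than the expected global count:
\begin{equation}\tag{L}\label{L}
\begin{gathered}
\text{there are }a'<a\text{ and }n_0\text{ such that, for all }n\ge n_0\text{ and }d\ge1,\\
|\{x\in\Hom(\Gamma_{K_d},G)\mid h(x)=n\}|\le q^{a'dn}.
\end{gathered}
\end{equation}
Under \eqref{L}, the supremum is attained by finitely many types, which we call \emph{dominant}. Let $N$ be the normal subgroup generated by their inertia groups. Let $b$ be the total number of orbits of $G\times\Gamma_{\F_q}$ on the top-dimensional geometric components of the dominant $Y_\tau$.

A homomorphism from $\Gamma_F$ to a finite group is \emph{geometric} if its restriction to $\Gamma_{F\overline\F_q}$ is surjective. Define
\begin{equation}\label{eq:Z}
Z(T):=\frac1{|G/N|}\sum_{\substack{\psi:\Gamma_F\to G/N\\ \text{geometric}}}\ \prod_P\ \frac1{|N|}\sum_{\substack{x:\Gamma_P\to G\\ \text{lifting }\psi|_{\Gamma_P}}}(q^{-a}T)^{\deg P\cdot h(x)},
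\end{equation}
omitting terms of infinite height. When $N=G$, this is the Malle--Bhargava Euler product.

\begin{theorem}[cf.\ \S\ref{sn:asymp}]\label{thm:count}
Let $G\ne1$ be a finite $p$-group and $h$ a height satisfying \eqref{L}. Assume that some geometric $\varphi:\Gamma_F\to G$ has finite height. Then there is a periodic function $\mathcal C:\Z\to\mathbb R_{\ge0}$ such that
\[
\frac1{|G|}\,|\{\varphi:\Gamma_F\to G\text{ geometric}\mid h(\varphi)=n\}|=q^{an}n^{b-1}\left(\mathcal C(n)+O\!\left(\frac{(\log n)^{O(1)}}n\right)\right).
\]
The coefficient of $T^n$ in $Z(T)$ is $\mathcal C(n)n^{b-1}+O(n^{b-2})$, and the mean value of $\mathcal C$ is
\[
\frac1{(b-1)!}\lim_{T\to1}(1-T)^bZ(T)>0.
\]
\end{theorem}

\begin{corollary}\label{cor:uncond}
The conclusion of Theorem~\ref{thm:count} holds unconditionally, for every $F$, in the following cases.
\begin{enumerate}
\item[(a)] $G\neq1$ is any finite $p$-group, $v$ is large enough, and the extensions whose last jumps are all at most $v$ are counted by discriminant.
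\item[(b)] Extensions are counted by last jump, and $G\neq1$ has an elementary abelian subgroup of rank $r$ with $(1-\frac1p)\log_p|G|<r+1$. This includes the Sylow $p$-subgroups of all symmetric groups and, for $p=2$, all unitriangular groups over the fields $\F_{2^f}$.
\end{enumerate}
\end{corollary}

\subsection{Strategy and outline of the paper}

We do not parametrize extensions. We let automorphisms of the local fields act on a family of local homomorphisms, and we show that the obstruction to its being global equidistributes.

Section~\ref{sn:prelim} describes this obstruction for abelian kernels, in terms of logarithmic differentials. These also appear in the abelian case \cite{Lag,Pot}. It then gives a van der Corput inequality, which replaces $G$ by a quotient of a fiber product of two copies of $G$ in which the relevant normal subgroup has a smaller lower central series. This construction is modeled on the proof of the quantitative Leibman theorem by Green and Tao \cite{GT}. The idea of taking differences at several primes to simplify the behavior of Frobenius elements comes from Smith's work \cite{Smi}. In the wild setting, we can take differences without moving the places.

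Section~\ref{sn:local} proves two estimates for the orbits of $\cA_K$. They are used in Section~\ref{sn:deep} to prove Theorem~\ref{thm:deep}. Sections~\ref{sn:many} and~\ref{sn:asymp} prove Theorems~\ref{thm:many} and~\ref{thm:count}, and are independent of Sections~\ref{sn:local} and~\ref{sn:deep}.

\subsection{Possible improvements}

Theorems~\ref{thm:deep} and~\ref{thm:many} are unconditional. We expect \eqref{L} to hold for the discriminant and the last jump for every $p$-group, but we do not prove this. It is a purely local statement. Our principles also leave out extensions with shallow ramification at only a few places of large degree, which prevents us from obtaining a power-saving error term in Theorem~\ref{thm:count}.

\subsection{Terminology and notation}

Homomorphisms and cocycles are continuous. For a finite set $S$ of places, $\Gamma_S$ is the Galois group of the maximal extension of $F$ unramified outside $S$, and $\deg S:=\sum_{P\in S}\deg P$. Finite sets and compact groups carry their uniform probability measures, and $\E$ denotes expectation. We write $\wp(f):=f^p-f$ and $e_p(n):=e^{2\pi in/p}$. For ramification theory we refer to \cite{Ser}.

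The letter $c$ denotes a large constant, which may change at each occurrence. All constants depend only on $F$, $G$, $\psi_0$ and, in Section~\ref{sn:asymp}, on $h$.

\section{Preliminaries}\label{sn:prelim}

In this section, we fix a finite group $H$ and a surjection $\psi_0:\Gamma_F\to H$. All groups $G$ come with a surjection onto $H$ whose kernel is a finite $p$-group. \emph{Normal subgroups} are always taken inside this kernel, and homomorphisms from Galois groups to $G$ are always lifts of $\psi_0$. A \emph{module} is a finite $\Gamma_S$-module of $p$-power order whose composition factors are $H$-modules.

\subsection{The obstruction group}

\begin{lemma}\label{lem:ob}
There is a finite set $S_0\ne\emptyset$, containing the places where $\psi_0$ ramifies, such that the following hold for all finite $S\supseteq S_0$ and all modules $M$.
\begin{enumerate}
\item[(a)] The restriction map $Z^1(\Gamma_S,M)\to\prod_{P\in S}Z^1(\Gamma_P,M)$ is injective. Its cokernel $\Ob_S(M)$ has order $|M|^{|S|-1}$ and is an exact functor of $M$.
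\item[(b)] For finite $S'\supseteq S$, extension by zero identifies $\Ob_S(M)$ with the quotient of $\Ob_{S'}(M)$ by the unramified cocycles at the places of $S'\setminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\neq\emptyset$, the groups $\Gamma_S$ and $\Gamma_P$ have $p$-cohomological dimension at most $1$ \cite[X, 5.1]{SGA}. Hence the functors $Z^1$ are exact, and it suffices to prove (a) for simple modules $M$.

Let $U$ be the complement of $S$ in the curve of $F$. The groups $H^i_c(U_{\overline\F_q},M)$ are finite, and vanish for $i\ne1$ \cite[X, 5.2]{SGA}. So $H^1_c(U,M)$ and $H^2_c(U,M)$ have the same order. They fit into an exact sequence \cite[II, 2.3]{Mil}
\[
0\to H^0(\Gamma_S)\to\bigoplus_{P\in S}H^0(\Gamma_P)\to H^1_c\to H^1(\Gamma_S)\to\bigoplus_{P\in S}H^1(\Gamma_P)\to H^2_c\to0 .
\]
The cohomology of each Galois group is computed by the complex $[M\to Z^1]$. Comparing Euler characteristics, we see that the restriction map has finite kernel and cokernel, with $|\mathrm{coker}|/|\ker|=|M|^{|S|-1}$.

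Enlarging $S$ can only shrink the kernel, because a cocycle vanishing on $\Gamma_P$ is unramified at $P$. The zero set of a nonzero cocycle is a proper open subgroup. It misses a conjugacy class, so by Chebotarev's theorem it does not contain every $\Gamma_P$. Hence the kernel vanishes for large $S$, for each of the finitely many simple modules. This proves (a).

By (a), a global cocycle which is unramified outside $S$ and vanishes on $\Gamma_P$ for $P\in S$ is zero. So the $|M|^{|S'\setminus S|}$ families of unramified cocycles inject into $\Ob_{S'}(M)$. The map in (b) is clearly injective, and both sides have the same order.
\end{proof}

From now on, $S\supseteq S_0$. A \emph{tuple} is an element $x\in\prod_{P\in S}\Hom(\Gamma_P,G)$. It is \emph{global} if it is the restriction of some $\varphi:\Gamma_S\to G$. By Lemma~\ref{lem:ob}(a) and induction on $|G|$, this $\varphi$ is unique. We put
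\[
\rho_G(x):=\begin{cases}|G|^{|S|-1}&\text{if $x$ is global,}\\0&\text{otherwise,}\end{cases}
\qquad\qquad \rho_{G/N}(x):=\rho_{G/N}(x\bmod N).
\]

Let $M$ be an abelian normal subgroup, and suppose that $x\bmod M$ is global. The corresponding homomorphism makes $M$ a module, and it has a lift $\varphi:\Gamma_S\to G$ since $H^2(\Gamma_S,M)=0$. The class $\ob(x)\in\Ob_S(M)$ of the family of cocycles $(x_P\cdot\varphi^{-1})_P$ is independent of $\varphi$, and it vanishes exactly when $x$ is global. Summing over the characters $\omega$ of $\Ob_S(M)$ gives
\begin{equation}\label{eq:fourier}
\rho_G(x)-\rho_{G/M}(x)=\rho_{G/M}(x)\sum_{\omega\ne1}\omega(\ob x).
\end{equation}

Let $\cD_S(M)$ be the group of those characters which are trivial on all local coboundaries. Conjugating $x_P$ by an element of $M$ changes $\ob(x)$ by a local coboundary. Therefore, after averaging over such conjugations, only the terms with $\omega\in\cD_S(M)$ remain in \eqref{eq:fourier}.

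By Lemma~\ref{lem:ob}(b), $\cD_S(M)$ is the subgroup of $\cD_{S'}(M)$ formed by the characters that are trivial on unramified cocycles at $S'\setminus S$. In particular, each $\omega\in\cD_S(M)$ has a local component $\omega_P$ at every place $P$.

\subsection{Logarithmic differentials}

Suppose that $pM=0$, and that $M$ is split by a finite Galois extension $L|F$ unramified outside $S$. Let $L_P$ be its completion at the chosen place above $P$, and put $V_P:=(M\otimes_{\F_p}L_P)^{\Gamma_P}$. Artin--Schreier theory gives $H^1(\Gamma_P,M)=V_P/\wp V_P$.

\begin{lemma}\label{lem:diff}
For each $\omega\in\cD_S(M)$, there is a unique Galois-equivariant linear map $M\to\Omega^1_L$, $m\mapsto\omega_m$, such that
\begin{equation}\label{eq:res}
\omega_P(f)=e_p\bigl(\Tr\Res_P\langle f,\omega\rangle\bigr)\qquad\text{for all }P\text{ and }f\in V_P .
\end{equation}
Here $\langle\sum m_i\otimes f_i,\omega\rangle:=\sum f_i\omega_{m_i}$, and the trace is taken down to $\F_p$. The forms $\omega_m$ are fixed by the Cartier operator. Their poles are simple and lie above $S$.
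\end{lemma}

\begin{proof}
Let $V:=(M\otimes\cO_{L,S})^{\Gamma_S}$, a projective module over the ring $\cO_S$ of $S$-integers. The character $\omega$ is a continuous character of $(\bigoplus_{P\in S}V_P)/V$. By Serre duality, it is given by residues against an element of $\Hom_{\cO_S}(V,\Omega^1_{\cO_S})$, that is, by an equivariant map $m\mapsto\omega_m$ into forms regular outside $S$. This map is determined by any one local component, so it does not change when $S$ is enlarged. Thus \eqref{eq:res} holds at every place.

The Cartier operator is adjoint to Frobenius for this pairing, and $\omega_P$ is trivial on $\wp V_P$. So the $\omega_m$ are fixed by the Cartier operator, and hence have at most simple poles.
\end{proof}

If $L$ is cut out by $\psi:\Gamma_S\to G/N$, the Riemann--Hurwitz formula shows that
\begin{equation}\label{eq:zeros}
\begin{gathered}
\text{a nonzero form with at most simple poles, all above $S$,}\\
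\text{has at most $c\,(\deg S+\lj(\psi))$ zeros.}
\end{gathered}
\end{equation}
This holds on each geometric component of the curve of $L$, with zeros counted with multiplicity.

\subsection{The van der Corput step}

Let $\gamma_k(N)$ be the lower central series of a finite $p$-group $N$, with $\gamma_1(N)=N$. We say that $N'$ is \emph{simpler} than $N$ if $|\gamma_k(N')|<|\gamma_k(N)|$ at the largest $k$ where these orders differ. This relation is well-founded, and proper quotients of $N$ are simpler than $N$.

Let $A\subseteq N$ be normal subgroups of $G$ with $[A,N]\ne1$. Put $A_1:=A$ and $A_{k+1}:=[A_k,N]$. Let $r\ge2$ be maximal with $A_r\ne1$, and choose a minimal normal subgroup $Z\subseteq A_r$ of $G$. It is elementary abelian, and $G$ acts on it through $H$. With $\Delta$ denoting the diagonal, define
\begin{equation}\label{eq:Gprime}
G':=\frac{G\times_{G/A}G}{\Delta Z},\qquad N':=\frac{N\times_{N/A_2}N}{\Delta Z},\qquad Z':=\frac{Z\times Z}{\Delta Z}.
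\end{equation}
Then $Z'\subseteq N'$ are normal in $G'$, and $(g',g)\mapsto(g'g^{-1},g)$ induces an isomorphism
\[
G'/N'\simeq(A/A_2)\rtimes(G/N).
\]

\begin{lemma}\label{lem:group}\leavevmode
\begin{enumerate}
\item[(a)] $N'$ is simpler than $N$.
\item[(b)] For each normal subgroup $N''\subsetneq N'$ of $G'$, there is a normal subgroup $N_0\subsetneq N$ of $G$ such that the second projection induces a map $G'/N''\to G/N_0$.
\item[(c)] Let $(z,\psi):\Gamma_S\to G'/N'$ be a non-surjective homomorphism with $\psi$ surjective. Then $z\bmod A_0$ factors through $\psi$, for some $A_0\supseteq A_2$ which is maximal among the normal subgroups of $G$ strictly contained in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $N\times_{N/A_2}N=A_2\rtimes N$. Since $[A_i,\gamma_j(N)]\subseteq A_{i+j}$, induction gives $\gamma_k(A_2\rtimes N)\subseteq A_{k+1}\rtimes\gamma_k(N)$. So for $k\ge r$, the group $\gamma_k(N')$ is the image of $\Delta\gamma_k(N)$. Its order is at most $|\gamma_k(N)|$. The inequality is strict for $k=r$, because $Z\subseteq\gamma_r(N)$.

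(b) We may assume that $N'/N''$ is a chief factor of $G'$. It is then centralized by every normal $p$-subgroup. Hence $N''$ contains the image of $[A\times1,\Delta N]=A_2\times1$, which is the kernel of the second projection $N'\to N/Z$. Take for $N_0/Z$ the image of $N''$.

(c) The image of $(z,\psi)$ meets $A/A_2$ in a proper submodule. Let $A_0/A_2$ be a maximal submodule containing it.
\end{proof}

\begin{lemma}\label{lem:vdc}
Let $x,x'$ be independent, identically distributed random tuples on $S$, whose reduction modulo $A$ is constant. Then
\[
\bigl|\E\rho_G(x)-\E\rho_{G/Z}(x)\bigr|^2\le|G|^{|S|}\,\bigl(\E\rho_{G'}(x',x)-\E\rho_{G'/Z'}(x',x)\bigr).
\]
\end{lemma}

\begin{proof}
For a character $\omega$ of $\Ob_S(Z)$, put $f_\omega(x):=\rho_{G/Z}(x)\,\omega(\ob x)$. By \eqref{eq:fourier} and the Cauchy--Schwarz inequality, the left-hand side is at most
\[
|Z|^{|S|-1}\sum_{\omega\ne1}|\E f_\omega(x)|^2=|Z|^{|S|-1}\,\E\sum_{\omega\ne1}f_\omega(x')\overline{f_\omega(x)}.
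\]
The pair $(x',x)$ is global modulo $Z'$ if and only if $x$ and $x'$ are both global modulo $Z$, since the two global homomorphisms then agree modulo $A$ by uniqueness. In that case, $\ob(x',x)=\ob x'-\ob x$ under the identification $Z'\simeq Z$. By \eqref{eq:fourier} for $G'$, the last sum equals $|G/A|^{|S|-1}(\rho_{G'}-\rho_{G'/Z'})(x',x)$.
\end{proof}

By convexity, the lemma also holds when its hypotheses are satisfied conditionally on some auxiliary random data, provided that $|S|$ is fixed.

\section{Orbits of automorphisms of local fields}\label{sn:local}

In this section, $K=\F_Q(\!(t)\!)$, $\Gamma=\Gamma_K$, $\cA=\cA_K$ and $\cO=\F_Q[\![t]\!]$. The valuation on $\overline K$ is normalized by $\val t=1$. Constants depend only on $|G|$. We write $\theta^{[n]}:=t^n\partial_t^{[n]}$, where $\partial_t^{[n]}$ is the $n$-th Hasse derivative on $K^\sep$, and $\theta:=\theta^{[1]}$.

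\subsection{Taylor expansions}

\begin{lemma}\label{lem:taylor}
Let $L|K$ be a finite Galois extension with ramification index $e$ and last jump at most $u$. Let $\Psi$ be the inverse of its Herbrand function $\phi$. For $b\in K$ with $\val b>u$, the automorphism $t\mapsto t(1+b)$ extends to an automorphism $\beta_b$ of $L$ commuting with $\Gal(L|K)$, given by $\beta_bf=\sum_nb^n\theta^{[n]}f$. These automorphisms form a group. For $n\ge1$,
\[
\val(\theta^{[n]}f)\ge\val f+\Psi(u)/e-nu ,
\]
with equality if $n=1$ and $p\nmid e\val f$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $L$, and view $t$ as a power series in $\varpi$. By Weierstrass preparation, $\Pi(\eta):=t(\varpi(1+\eta))/t-1$ is a unit times $\prod_\sigma(\eta+1-\sigma\varpi/\varpi)$, where $\sigma$ runs over the wild inertia group. Hence $\Pi$ maps the disc $e\val\eta>\Psi(u)$ isomorphically onto the disc $\val b>u$, and its inverse satisfies
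\[
\val\eta(b)=\Psi(u)/e+\val b-u .
\]
Let $\beta_b$ fix the residue field and send $\varpi$ to $\varpi(1+\eta(b))$. It is the only extension of $t\mapsto t(1+b)$ which fixes the residue field and has $\eta$ in this disc. So the $\beta_b$ form a group and commute with $\Gal(L|K)$.

The series $f(\varpi(1+\eta(b)))-f=\sum_{n\ge1}b^n\theta^{[n]}f$ has valuation at least $\val f+\val\eta(b)$ on the whole disc, with equality if $p\nmid e\val f$. The bounds on its coefficients follow.
\end{proof}

For an integer $k>u$, the Haar measure on $\{\beta_b\mid b\in t^k\cO\}$ is the additive Haar measure in $b$. The filtration of this group by $\val b$ has successive quotients of order $Q$.

\subsection{Large orbits with small differences}

\begin{lemma}\label{lem:rich}
Let $x:\Gamma\to G$ have last jump $v$, and let $c\le R\le v/c$. There is a closed subgroup $B\subseteq\cA$ with $|Bx|\ge Q^{R/c}$ such that, for every $\beta\in B$, the map $\beta x\cdot x^{-1}$ is trivial on $\Gamma^{cR}$ and takes values in an elementary abelian $p$-subgroup of $x(\Gamma^{v/2})$.
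\end{lemma}

\begin{proof}
There are at most $|G|$ jumps. After dividing $R$ by a bounded power of $5$, we may assume that none lies in $[v-5R,v-R)$. Let $A:=x(\Gamma^{v-R})$, and let $L$ be the fixed field of $x^{-1}(A)$. We apply Lemma~\ref{lem:taylor} with $u:=v-5R$. Put $k:=\lceil v-2R\rceil$, and let $B_0\subseteq\cA$ consist of all extensions of the $\beta_b$ with $b\in t^k\cO$. For $\beta\in B_0$, the map $\beta x\cdot x^{-1}$ takes values in $A$.

The lower jumps of $A$ lie in an interval $[w,w+|G|R]$ with $w\ge v/2>|G|R$. Commutators and $p$-th powers of elements of $A$ have lower jump at least $2w$. So $A$ is elementary abelian.

Let $\chi\neq0$ be a character $A\to\F_p$. Then $\chi\circ x|_{\Gamma_L}$ is the Artin--Schreier character of some $f\in L$ with $e\val f=-\Psi(v_\chi)$ prime to $p$, where $v_\chi\in[v-R,v]$. Lemma~\ref{lem:taylor} gives $\val(b^n\theta^{[n]}f)\ge n(\val b-u)-(v_\chi-u)$, which is at least $R$ for $n\ge2$. Writing $\equiv$ for congruence modulo elements of positive valuation, we obtain
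\begin{equation}\label{eq:linear}
\beta_bf-f\equiv b\,\theta f,\qquad\val(b\,\theta f)=\val b-v_\chi\ge-2R .
\end{equation}
Thus $\beta x$ and $x$ agree on $\Gamma_L^{3eR}$, which contains $\Gamma_L\cap\Gamma^{3eR}$. This leaves at most $c$ possibilities for the restriction of $\beta x$ to $\Gamma^{3eR}$. So the subgroup $B\subseteq B_0$ fixing $x|_{\Gamma^{3eR}}$ has index at most $c$. It remains to bound $|B_0x|$ from below.

Let $K'=\kappa'(\!(t')\!)$ be the maximal tame subextension of $L|K$, with ramification index $e'$. Choose $\chi\neq0$ invariant under the $p$-group $\Gal(L|K')$. For $\sigma$ in this group, we have $\sigma f-f=\wp(g_\sigma)$ with $g_\sigma\in L$ and $\val g_\sigma\ge(\val f)/p$. Therefore $(\sigma-1)(b\,\theta f)=-b\,\theta g_\sigma$ has valuation at least
\[
-2R+(1-1/p)\Psi(v_\chi)/e\ \ge\ v/(8e).
\]
As in the Ax--Sen theorem, we deduce that $b\,\theta f$ is close to a purely inseparable element. The different of $L|K$ has valuation at most $u+1$, so there is $\lambda\in L$ with $\Tr_{L|K'}\lambda=1$ and $\val\lambda\ge-v$. Let $n$ be minimal with $p^n>8|G|$, and put
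\[
\xi:=\sum_{\sigma\in\Gal(L|K')}\sigma\bigl(\lambda^{1/p^n}\theta f\bigr)\in K'^{1/p^n}.
\]
Then $b\xi\equiv b\,\theta f$ for all $b\in t^k\cO$.

Suppose that $k\le\val b<v-R$ and that some extension of $\beta_b$ fixes $x$. By \eqref{eq:linear}, the Artin--Schreier character of $\Gamma_{K'}$ defined by $b\xi$ is trivial on $\Gamma_L$. So its last jump takes one of at most $c$ values. We now compute this jump.

Write $\xi=\sum_{j=0}^n\xi_j$, where $\xi_j$ collects the monomials in $t'$ whose exponent has denominator exactly $p^j$. The character is also defined by $\sum_j(b\xi_j)^{p^j}\in K'$. When $\xi_j\neq0$, the $j$-th term has pole order
\[
s_j:=-p^je'(\val b+\val\xi_j),
\]
which is prime to $p$ for $j\ge1$. The $s_j$ are decreasing affine functions of $\val b$ with distinct slopes, and their maximum is positive by \eqref{eq:linear}. Exclude the at most $c$ values of $\val b$ where two of them agree, and the residue class modulo $p$ where $p\mid s_0$. For the remaining values, the last jump is $\max_js_j$, which determines $\val b$.

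So $\val b$ avoids at least $(1-1/p)R-c$ of the integers in $[k,v-R)$. Hence the stabilizer of $x$ has index at least $Q^{(1-1/p)R-c}$ in $B_0$.
\end{proof}

\subsection{Character sums over orbits}

Let $L|K$ be Galois of degree at most $|G|$, and let $M$ be an $\F_p[\Gal(L|K)]$-module of order at most $|G|$. Put $V:=(M\otimes L)^\Gamma$, with the valuation given by the minimum over coordinates. Elements of positive valuation lie in $\wp V$. The \emph{depth} of a class in $H^1(\Gamma,M)=V/\wp V$ is the least $R\ge0$ such that it has a representative with $\val f\ge-R$. Counting representatives gives
\begin{equation}\label{eq:depthcount}
|\{z\in Z^1(\Gamma,M)\text{ of depth}<n\}|\le|M|\,Q^{n\dim M}\qquad(n\in\Z_{\geq1}).
\end{equation}
The group $\cA(L)$ of those $\alpha\in\cA$ which preserve $L$ and commute with $\Gal(L|K)$ acts on $V/\wp V$, preserving depth.

\begin{lemma}\label{lem:charsum}
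Let $m\mapsto\omega_m=W_m\,dt$ be an equivariant linear map from $M$ to the Cartier-fixed forms on $L$, and let $\omega$ be the character of $V/\wp V$ defined by \eqref{eq:res}. Let $u\ge1$ bound the last jump of $L|K$, and assume that $\val W_m\le u$ for all $m\ne0$. If $z$ has depth $R\ge cu$, then
\[
\bigl|\E_{\alpha\in\cA(L)}\,\omega(\alpha z)\bigr|\le Q^{-R/c}.
\]
\end{lemma}

\begin{proof}
Let $f$ represent $z$, with $\val f=-R$. Since $\theta^p=\theta$, we have $f-\theta^{p-1}f=g^p$ for some $g\in V$, the power being taken coordinatewise. If $\val(\theta^{p-1}f)>-R$, then $\theta^{p-1}f+g$ is a representative of larger valuation, which is impossible. By Lemma~\ref{lem:taylor}, it follows that $\val(\theta f)\le-R+cu$.

Let $W=(W_1,\dots,W_r)$ be the values of $W_m$ on a basis of $M$. The forms have at most simple poles, so $\val W_i\ge-2u$. Consider the series
\[
\Theta(b):=\langle\theta f,\beta_bW\rangle=\sum_na_nb^n,\qquad a_n=\langle\theta f,\theta^{[n]}W\rangle,\qquad\val a_n\ge-R-(n+3)u .
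\]
The $j$-th iterate of the Cartier operator sends $W_i\,dt$ to $(\partial_t^{[p^j-1]}W_i)^{1/p^j}dt$. Hence $\partial_t^{[p^j-1]}W_i=W_i^{p^j}$. The Moore determinant $\det(W_i^{p^j})_{1\le i\le r,\,0\le j<r}$ is a product of at most $p^r$ of the $W_m$ with $m\ne0$, so its valuation is at most $cu$. Inverting this matrix, we find $n_0<p^r$ with $\val a_{n_0}\le-R+cu$.

Choose an integer $\ell$ with $u<\ell\le cu$, large enough that on the disc $\val b\ge\ell$, every term of $\Theta$ of index $n>n_0$ is smaller than the term of index $n_0$. By Weierstrass preparation, on this disc $\Theta$ is the product of a function of constant valuation at most $-R+cu$ and of a monic polynomial in $b/t^\ell$ of degree at most $n_0$. Put $k:=\lceil2R/3\rceil$. If $\val\Theta(b)\ge-k$, then the difference between $b/t^\ell$ and one of the roots has valuation at least $R/c$. So
\begin{equation}\label{eq:sublevel}
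\Pr_{b\in t^\ell\cO}\bigl(\val\Theta(b)\ge-k\bigr)\le Q^{-R/c}.
\end{equation}

Since $z$ may be replaced by any element of its orbit, it suffices to average over $\alpha=\beta_{b'}\beta_b^{-1}$, with $b\in t^\ell\cO$ and $b'\in t^k\cO$. Put $f_b:=\beta_b^{-1}f$. By Lemma~\ref{lem:taylor}, $\beta_{b'}f_b\equiv f_b+b'\theta f_b$. So the average over $b'$ vanishes unless $\val\langle\theta f_b,W\rangle\ge-k$. By the chain rule, this valuation equals $\val\Theta(b)$. We conclude by \eqref{eq:sublevel}.
\end{proof}

\section{Deep ramification at fixed places}\label{sn:deep}

In this section, we keep the setting of Section~\ref{sn:prelim}. The induction requires a relative form of Theorem~\ref{thm:deep}, which is uniform in the quotient extension.

\begin{proposition}\label{prop:deep}
For each normal subgroup $N$ of $G$, there is a constant $C$ with the following property. Let $y$ be a tuple on $S$ such that $y\bmod N$ is the restriction of a surjection $\psi:\Gamma_S\to G/N$. Let $D\ge\deg S+\lj(\psi)$, and assume that $\lj(y\bmod N_0)\ge CD$ for all normal subgroups $N_0\subsetneq N$ of $G$. Let $x$ be uniformly distributed in the orbit of $y$ under $\prod_{P\in S}(N\times\cA_P(\psi))$. Then
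\[
|\E\rho_G(x)-\rho_{G/N}(y)|\le q^{-D}.
\]
\end{proposition}

If $y\bmod N$ is not global, both terms vanish and the conclusion is trivial.

\begin{proof}
The case $N=1$ is clear. We assume the result for all pairs in which the normal subgroup is simpler than $N$. We use a large constant $\lambda$, and then take $C$ large in terms of $\lambda$. The constants $c$ do not depend on $\lambda$. Note that $|S|\le D$.

\medskip\noindent\textbf{Choice of the variation.}
Put $R_P:=\lambda D\lj(y_P)/\lj(y)$, so that $\sum_P\deg P\cdot R_P=\lambda D$ and $R_P\le(\lambda/C)\lj(y_P)$. If $R_P\ge c\,(1+\lj(\psi|_{\Gamma_P}))$, let $B_P$ be the group given by Lemma~\ref{lem:rich} for $y_P$ and $R_P$. The differences in that lemma then lie in $N$, so $B_P\subseteq\cA_P(\psi)$. At the other places, which contribute at most $cD$ to the sum, put $B_P:=1$. The orbit of $y$ under $B:=\prod B_P$ has at least $q^{E}$ elements, where $E=\lambda D/c$.

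For a normal subgroup $A\subseteq N$, let $B(A)$ be the stabilizer of $y\bmod A$ in $B$. Choose $A\neq1$ minimal such that $\log_q|B(A)y|\ge E\log|A|/\log|N|$. This is possible because $A=N$ qualifies. By minimality,
\begin{equation}\label{eq:spread}
[B(A):B(A_0)]\ge q^{\lambda D/c}\qquad\text{for all normal subgroups }A_0\subsetneq A .
\end{equation}
So $A$ is normally generated by the values of the maps $z_\beta:=\beta y\cdot y^{-1}$ for $\beta\in B(A)$. These values have order dividing $p$. Below, $n\in N^S$, $\alpha\in\prod\cA_P(\psi)$ and $\beta,\beta'\in B(A)$ are independent and uniform.

\medskip\noindent\textbf{First case: $[A,N]\ne1$.}
Form the groups \eqref{eq:Gprime}. With $g,g'\in A_2^S$ independent and uniform, put
\[
x:=gn\alpha\beta y,\qquad x':=g'n\alpha\beta'y .
\]
Both are uniform in the orbit of $y$, and Lemma~\ref{lem:vdc} applies conditionally on $(n,\alpha)$. The pair $(x',x)$ is a uniform $N'^S$-conjugate of the tuple $w:=\alpha(\beta'y,\beta y)$. The distribution of $w$ is unchanged if we apply to it a uniform element of the stabilizer of $w\bmod N'$ in $\prod\cA_P$. We check the hypotheses of the proposition for $(G',N',w)$.

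For $u>cR_P+\lj(\psi|_{\Gamma_P})$, the group $w_P(\Gamma_P^u)$ lies in the image of $\Delta N$. So we may take $D':=c\lambda D$ in place of $D$. By Lemma~\ref{lem:group}(b), we have $\lj(w\bmod N'')\ge CD$ for all normal $N''\subsetneq N'$, which suffices if $C$ is large.

Suppose that $w\bmod N'$ comes from a non-surjective global homomorphism. By Lemma~\ref{lem:group}(c), for some $A_0\subsetneq A$, the family $\alpha(\beta'y\cdot(\beta y)^{-1})\bmod A_0$ is the restriction of one of at most $c$ maps factoring through $\psi$. These restrictions are fixed by $\alpha$. By \eqref{eq:spread}, this event has probability at most $cq^{-\lambda D/c}$.

Outside this event, the induction hypothesis applies to $(G',N')$ and to $(G'/Z',N'/Z')$, with the same main term $\rho_{G'/N'}(w)$. Lemma~\ref{lem:vdc} now gives
\[
|\E\rho_G(x)-\E\rho_{G/Z}(x)|^2\le c^{D}q^{-\lambda D/c}\le\tfrac14q^{-2D}.
\]
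We conclude by the induction hypothesis for $(G/Z,N/Z)$, with $2D$ in place of $D$.

\medskip\noindent\textbf{Second case: $[A,N]=1$.}
Now $A$ is elementary abelian, and it is a module through $\psi$. Take $x:=n\alpha\beta y$. Then $x\bmod A$ does not depend on $\beta$, and when it is global we have $\ob(x)=\ob(n\alpha y)+[\alpha z_\beta]$. By \eqref{eq:fourier} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:case2}
|\E\rho_G(x)-\E\rho_{G/A}(x)|^2\le c^{D}\max_{1\ne\omega\in\cD_S(A)}\E_{\beta,\beta'}\prod_{P\in S}\bigl|\E_{\alpha_P}\,\omega_P(\alpha_Pz_P)\bigr|,\qquad z:=z_{\beta'}-z_\beta .
\end{equation}
Fix $\omega\neq1$. Let $A_0\subsetneq A$ be the kernel of the map $m\mapsto\omega_m$ of Lemma~\ref{lem:diff}. It is normal in $G$, because $\psi$ is surjective. Let $u_P\geq1$ be the least number satisfying the hypotheses of Lemma~\ref{lem:charsum} at $P$, for $M:=A/A_0$ and the field cut out by $\psi$. By \eqref{eq:zeros}, we have $\sum\deg P\cdot u_P\le cD$.

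Let $\delta_P$ be the depth of $z_P\bmod A_0$. By \eqref{eq:depthcount}, at most $q^{c(E'+D)}$ families of cocycles satisfy $\sum\deg P\cdot\delta_P\le E'$. By \eqref{eq:spread}, each of them occurs with probability at most $q^{-\lambda D/c}$. So outside an event of probability at most $q^{-\lambda D/c}$, we have $\sum\deg P\cdot\delta_P\ge\lambda D/c$. The places with $\delta_P<cu_P$ contribute at most $cD$ to this sum. Applying Lemma~\ref{lem:charsum} at the others, we see that the product in \eqref{eq:case2} is at most $q^{-\lambda D/c}$.

Thus \eqref{eq:case2} is at most $\frac14q^{-2D}$. We conclude by the induction hypothesis for $(G/A,N/A)$, with $2D$ in place of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
Take $H=G/N$. Add to $S$ the places $P\in S_0\setminus S$, letting $X_P$ be the set of the $|N|$ unramified lifts. This changes neither side of the formula. Apply Proposition~\ref{prop:deep} with $D=m/c$ to each orbit in $\prod X_P$. It shows that the proportion of global tuples is $|N|^{1-|S|}(1+O(q^{-D}))$.
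\end{proof}

\section{Averaging over the ramified places}\label{sn:many}

From now on, $H=1$, so that $G$ is a $p$-group. A \emph{random chart} of degree $d$ is a uniform place of degree $d$ together with a uniform chart at that place. The letter $I$ denotes inertia groups.

Fix a normal subgroup $N$, a tuple $y$ on a set $S_1\supseteq S_0$, and homomorphisms $y_i:\Gamma_{K_{d_i}}\to G$ for $1\le i\le k$, with $d_i\ge m$ and $y_i(I)\subseteq N$. Choose independent random charts $(P_i,\iota_i)$ of degrees $d_i$, and put $S:=S_1\cup\{P_1,\dots,P_k\}$. Let $x$ be obtained from $(y,\iota_1^*y_1,\dots,\iota_k^*y_k)$ by conjugating the components by independent uniform elements of $N$. If two of the $P_i$ coincide, or if one lies in $S_1$, we set all the functions $\rho$ equal to zero. Put
\[
s:=|S_1|+k,\qquad D:=\deg S_1+\lj(y)+\sum_id_i(1+\lj(y_i)).
\]

\begin{proposition}\label{prop:many}
There is a constant $C$ with the following property. Assume that:
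\begin{enumerate}
\item[(a)] if $y\bmod N$ is global, then it comes from a surjection $\psi:\Gamma_{S_1}\to G/N$;
\item[(b)] for each normal subgroup $N_0\subsetneq N$ of $G$, at least $C$ indices $i$ satisfy $y_i(I)\not\subseteq N_0$.
\end{enumerate}
Then $|\E\rho_G(x)-\E\rho_{G/N}(x)|\le C^s(Dq^{-m})^{1/C}$.
\end{proposition}

We use the same induction as before. We may assume that $N\ne1$ and that $Dq^{-m}\le1$. If $x\bmod N$ is global, then it is unramified at the $P_i$, so it comes from $\psi$. Hence we may also assume that $\psi$ exists.

\subsection{The non-abelian case}

Suppose that $N$ is not abelian. By (b), we may assume that the normal closure $A$ of $y_1(I)$ satisfies $[A,N]\ne1$. Form the groups \eqref{eq:Gprime}.

Condition on all the places, on the charts $\iota_i$ for $i\ge2$, and on the conjugating elements. Produce $x$ and $x'$ by choosing independent charts $\iota_1,\iota_1'$ at $P_1$, and by further conjugating all components by independent uniform elements of $A_2$. The reduction modulo $A$ is constant, since $y_1\bmod A$ is unramified and charts preserve the Frobenius element. So Lemma~\ref{lem:vdc} applies.

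Given $(P_1,\iota_1,\iota_1')$ with $P_1\notin S_1$, the pair $(x',x)$ is a random tuple of the kind considered in the proposition, for $(G',N')$. Its fixed places are $S_1\cup\{P_1\}$, and its moving data are the $(y_i,y_i)$ for $i\ge2$. The parameters $s$ and $D$ do not increase. Condition (b) holds with $C-1$ in place of $C$, by Lemma~\ref{lem:group}(b).

If (a) fails, Lemma~\ref{lem:group}(c) gives a normal subgroup $A_0$ of index $p$ in $A$ such that $\iota_1^*y_1$ and $\iota_1'^*y_1$ agree modulo $A_0$ on inertia. But $y_1\bmod A_0$ restricts to a nontrivial Artin--Schreier character of $I$, with some last jump $j\le D$. The substitution $t\mapsto\lambda t$ multiplies its leading coefficient by $\lambda^{-j}$. So this event has probability at most $cDq^{-m}$.

Outside this event, the induction hypothesis applies to $(G',N')$ and $(G'/Z',N'/Z')$, with the same main term. By Lemma~\ref{lem:vdc}, we obtain $|\E\rho_G-\E\rho_{G/Z}|\le c^s(Dq^{-m})^{1/c}$. We conclude by the induction hypothesis for $(G/Z,N/Z)$.

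\subsection{The abelian case}

Suppose that $N$ is abelian. By (b) and the pigeonhole principle, we may assume that $y_1(I)$ and $y_2(I)$ have the same normal closure $M\ne1$. It is a module through $\psi$. By the induction hypothesis for $(G/M,N/M)$, it suffices to bound
\begin{equation}\label{eq:abelian}
\E\rho_G(x)-\E\rho_{G/M}(x)=\E\Bigl(\rho_{G/M}(x)\sum_{1\ne\omega\in\cD_S(M)}\omega(\ob x)\Bigr).
\end{equation}

Put $d:=d_1$. Let $B\subseteq\cA_{K_d}$ be the subgroup acting trivially on the residue field $\overline\F_q$ of $K_d^\sep$. For $\beta\in B$, the map $z_\beta:=\beta y_1\cdot y_1^{-1}$ is a cocycle with values in $M$. Replacing $y_1$ by $\beta y_1$ changes neither the distribution of $x$ nor the value of $x\bmod M$. It multiplies $\omega(\ob x)$ by $\omega_{P_1}(\iota_1^*z_\beta)$.

For $\omega\in\cD_{S'}(M)$ and a chart $(P,\iota)$ of degree $d$, define
\[
\varepsilon(\omega,\iota):=\bigl|\E_{\beta\in B}\,\omega_P(\iota^*z_\beta)\bigr|
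\]
if $P\notin S'$ and $\iota^*y_1$ lifts $\psi|_{\Gamma_P}$. Put $\varepsilon(\omega,\iota):=0$ otherwise.

\begin{lemma}\label{lem:fewzeros}
If $S'\supseteq S_1$, $\deg S'\le2D$ and $1\neq\omega\in\cD_{S'}(M)$, then $\E_{(P,\iota)}\,\varepsilon(\omega,\iota)\le cDq^{-m}$.
\end{lemma}

\begin{proof}
Let $M_0$ be the largest submodule of $M$ such that $\omega$ is trivial on $\Ob_{S'}(M_0)$. It is normal in $G$ and does not contain $y_1(I)$. Dividing by $M_0$, we may assume that $M_0=1$.

Let $v\geq1$ be the last jump of $y_1$, an integer by the Hasse--Arf theorem. The normal closure $M'$ of $y_1(\Gamma^v)$ is elementary abelian. Lemma~\ref{lem:diff} attaches forms $\omega_{m'}$ to the elements $m'\in M'$, and $m'\mapsto\omega_{m'}$ is injective because $M_0=1$.

The distribution of $\iota$ is invariant under $B$. By the triangle inequality, we may therefore replace $B$ by the subgroup of those $\beta$ with $\beta t\equiv t+\lambda t^v\pmod{t^{v+1}}$ for some $\lambda\in\F_{q^d}$.

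Over a finite unramified extension of $K_d$, the homomorphism $y_1$ takes values in $M$. We view it as a character of the multiplicative group, by local class field theory. Then $y_1(1+wt^v)=\Tr(w\,\xi)$ for some nonzero $\xi\in M'\otimes\overline\F_q$, which does not depend on the chart. If $v\ge2$, a unit $u=1+u_1t+\cdots$ satisfies
\[
\beta^{-1}(u)/u\equiv1-\lambda u_1t^v\pmod{t^{v+1}}.
\]
By Schmid's residue formula \cite[XIV, \S5]{Ser}, $z_\beta$ thus agrees on inertia with the Artin--Schreier class of $\lambda'\xi/t$, where $\lambda'=\pm\lambda$ is uniform in $\F_{q^d}$. If $v=1$, then $y_1|_I$ is itself the class of $\pm\xi/t$. The same conclusion holds, with $\lambda'$ uniform in the complement of one element of $\F_{q^d}$.

For $P\notin S'$, the character $\omega_P$ is trivial on unramified cocycles. So \eqref{eq:res} gives
\[
\omega_P(\iota^*z_\beta)=e_p\bigl(\Tr(\lambda'\Res(t^{-1}\langle\xi,\omega\rangle))\bigr).
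\]
Here $\langle\xi,\omega\rangle$ is a form on $Y\times_{\F_q}\overline\F_q$, where $Y$ is the curve cut out by $\psi$. The chart determines a point of $Y(\overline\F_q)$. Unless the form vanishes at this point, the average over $\lambda'$ has absolute value at most $2q^{-d}$.

Cartier-fixed forms which are independent over $\F_p$ remain independent over $\overline\F_q$, on every geometric component. Hence $\langle\xi,\omega\rangle$ is nonzero on every component. By \eqref{eq:zeros}, it has at most $cD$ zeros. The point determined by a random chart lies above a uniform geometric point of degree $d$ of the base curve. So it is a zero with probability at most $cDq^{-d}$.
\end{proof}

For $i=1,2$, let $r_i(\omega)$ be the restriction of $\omega_{P_i}$ to unramified cocycles. Evaluation at Frobenius identifies it with a character of $M$. We split the sum \eqref{eq:abelian} into three parts.

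The characters with $r_1(\omega)=1$ lie in $\cD_{S\setminus\{P_1\}}(M)$. This group has order at most $c^s$ and does not depend on $(P_1,\iota_1)$. By Lemma~\ref{lem:fewzeros}, they contribute at most $c^sDq^{-m}$. By symmetry, the same bound holds for those with $r_1(\omega)\ne1$ and $r_2(\omega)=1$.

For the rest, fix a character $r\ne1$ of $M$, and condition on everything except the first two charts. Put
\[
\Sigma(\iota_1,\iota_2):=\rho_{G/M}(x)\sum_{r_1(\omega)=r,\ r_2(\omega)\ne1}\omega(\ob x).
\]
If $(P_2',\iota_2')$ is an independent copy of $(P_2,\iota_2)$, then
\[
|\E\Sigma|^2\le\E_{\iota_2,\iota_2'}\,\E_{\iota_1}\,\Sigma(\iota_1,\iota_2)\overline{\Sigma(\iota_1,\iota_2')}.
\]
The event $P_2=P_2'$ has probability at most $cDq^{-m}$. Outside it, consider a pair $(\omega,\omega')$ occurring in the product. The quotient $\omega/\omega'$ is trivial on unramified cocycles at $P_1$, but not at $P_2$. So it is a nontrivial element of $\cD_{S'}(M)$, where $S':=(S\setminus\{P_1\})\cup\{P_2'\}$ does not depend on $\iota_1$. Averaging over $\beta$ bounds the inner expectation by
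\[
c^s\sum_{1\ne\eta\in\cD_{S'}(M)}\E_{\iota_1}\,\varepsilon(\eta,\iota_1)\le c^sDq^{-m}.
\]
Thus \eqref{eq:abelian} has absolute value at most $c^s(Dq^{-m})^{1/2}$. This completes the proof of Proposition~\ref{prop:many}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Apply Proposition~\ref{prop:many} with $N=G$ and $S_1=S_0$, and average over the unramified tuples $y$ on $S_0$. For distinct places $P_i\notin S_0$, the conditional expectation of $\rho_G(x)$ is the ratio of the global count to $\prod\mu(y_i)$. This ratio is at most $c^k$ for any distinct places, by uniqueness of global homomorphisms. The $P_i$ are distinct and outside $S_0$ with probability $1-O(kDq^{-m})$. The theorem follows.
\end{proof}

\section{Global asymptotics}\label{sn:asymp}

In this section, we fix a $p$-group $G\neq1$ and a height $h$ satisfying \eqref{L}, and we prove Theorem~\ref{thm:count}.

\subsection{Local masses}\label{ss:masses}

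By \cite{Har,Kat}, homomorphisms $\Gamma_{\overline\F_q(\!(t)\!)}\to G$ correspond to \'etale $G$-covers of $\operatorname{Spec}\overline\F_q[t^{-1}]$ with a marked point above the origin. The origin also determines a Frobenius element $\Fr$ in the maximal pro-$p$ quotient of $\Gamma_{K_1}$.

If the last jump is bounded, the algebra of such a cover has a basis whose structure constants have bounded degree. Isomorphism, change of the marked point by $G$, and the type are first-order conditions on the coefficients. By elimination of quantifiers and of imaginaries in algebraically closed fields, each $Y_\tau$ is therefore a constructible set over $\F_q$ with a constructible action of $G$. Let $\Omega_\tau$ be its set of top-dimensional geometric components.

The homomorphisms $x:\Gamma_{K_d}\to G$ of type $\tau$ with $x(\Fr^d)=g$ correspond to the points of $Y_\tau$ on which $\Fr^d$ acts as $g$. By the Lang--Weil estimate, their number is
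\begin{equation}\label{eq:LW}
\bigl(\nu_{\tau,d}(g)+O_\tau(q^{-d/2})\bigr)\,q^{d\dim Y_\tau},
\end{equation}
where $\nu_{\tau,d}(g)$ counts the elements of $\Omega_\tau$ on which $\Fr^d$ and $g$ agree. This is a class function of $g$. Its mean $\bar\nu_{\tau,d}$ is the number of fixed points of $\Fr^d$ on $\Omega_\tau/G$.

There are finitely many types of bounded height. By \eqref{eq:LW} and \eqref{L}, we have $\dim Y_\tau\le a'h(\tau)$ when $h(\tau)$ is large and finite. So the dominant types form a finite nonempty set, and there is $\epsilon>0$ such that
\begin{equation}\label{eq:nondom}
\sum_{\substack{x:\Gamma_{K_d}\to G\text{ ramified,}\\ \text{not dominant}}}q^{-(a-\epsilon)d\,h(x)}\le c\,q^{-(1+\epsilon)d}.
\end{equation}

Let $\tau$ be dominant, and let $N_1$ be a normal subgroup containing its inertia groups. Let $\psi:\Gamma_F\to G/N_1$ be geometric, and put $D_\psi:=1+\lj(\psi)$. A ramified homomorphism to a $p$-group has last jump at least $1$, so the cover defined by $\psi$ has genus $O(D_\psi)$. By \eqref{eq:LW} and the effective Chebotarev theorem,
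\begin{equation}\label{eq:cheb}
\sum_{\substack{\deg P=d\\ \psi\text{ unramified at }P}}\frac{|\{\text{lifts of }\psi|_{\Gamma_P}\text{ of type }\tau\}|}{|N_1|}\,q^{-ad\,h(\tau)}
=\frac{\bar\nu_{\tau,d}}d+O\bigl(\min(1/d,\ D_\psi q^{-d/2})\bigr).
\end{equation}

\subsection{The predicted series}

Put
\[
\Phi(T):=\exp\Bigl(\sum_{\tau\text{ dominant}}\ \sum_{d\ge1}\frac{\bar\nu_{\tau,d}}dT^{d\,h(\tau)}\Bigr)=\prod_{\tau\text{ dominant}}\ \prod_{o}\bigl(1-T^{|o|h(\tau)}\bigr)^{-1},
\]
where $o$ runs over the Frobenius orbits in $\Omega_\tau/G$. The poles of $\Phi$ are roots of unity. They have order at most $b$, with equality at $T=1$.

\begin{lemma}\label{lem:analytic}
The quotient $Z(T)/\Phi(T)$ is holomorphic in a neighborhood of the closed unit disc. It is positive at $T=1$ if some geometric $\varphi$ has finite height.
\end{lemma}

\begin{proof}
Let $|T|\le q^\delta$, with $\delta>0$ small, and fix $\psi$ in \eqref{eq:Z}. Consider a place of degree $d$ where $\psi$ is unramified. By \eqref{eq:LW} and \eqref{eq:nondom}, its Euler factor is the exponential of its dominant terms, multiplied by $1+O(q^{-(1+\epsilon')d})$ for some $\epsilon'>0$. By \eqref{eq:cheb}, the product of these factors, divided by $\Phi$, extends holomorphically to our disc. It is bounded there by
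\[
c\exp\Bigl(c\sum_dq^{c\delta d}\min(1/d,D_\psi q^{-d/2})\Bigr)\le c\exp(cD_\psi^{1/2}).
\]

At a place where $\psi$ ramifies, no lift $x_P$ is dominant. Moreover, $D_\psi\le1+c\sum\deg P\cdot h(x_P)$, the sum being over these places. So the factor $\exp(cD_\psi^{1/2})$ is absorbed by the margin $\epsilon$ in \eqref{eq:nondom}. By uniqueness of global homomorphisms, at most $c$ homomorphisms $\psi$ have given ramified places and given restrictions there. Hence the sum over $\psi$ converges normally, being bounded by $c\prod_P(1+cq^{-(1+\epsilon)\deg P})$.

At $T=1$, all terms are nonnegative, and the term of $\varphi\bmod N$ is positive.
\end{proof}

By partial fractions, the coefficient $[T^n]Z(T)$ is $\mathcal C(n)n^{b-1}+O(n^{b-2})$, where $\mathcal C$ is periodic and nonnegative, with the mean value stated in Theorem~\ref{thm:count}.

\subsection{Main counting result}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
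Let $\mathcal X_n$ be the set of tuples $x$ of height $n$, on varying sets $S\supseteq S_0$, which are ramified at all places of $S\setminus S_0$. Put $w(x):=q^{-an}|G|^{-|S|}$. Define $\rho^*$ in the same way as $\rho$, but requiring the global homomorphism to be geometric. Then
\[
\frac{q^{-an}}{|G|}|\{\varphi\text{ geometric}\mid h(\varphi)=n\}|=\sum_{x\in\mathcal X_n}w(x)\rho_G^*(x),\qquad[T^n]Z(T)=\sum_{x\in\mathcal X_n}w(x)\rho^*_{G/N}(x).
\]
We must show that these sums differ by $O(n^{b-2}(\log n)^c)$.

By \eqref{eq:LW} and \eqref{eq:nondom}, for each fixed $\lambda\geq1$,
\begin{equation}\label{eq:crude}
\sum_{x\in\mathcal X_n}\lambda^{|S|}w(x)\ll_\lambda\prod_{\deg P\le n}(1+c\lambda q^{-\deg P})\ll_\lambda n^{c\lambda}.
\end{equation}
In particular, the tuples with $|S|>(\log n)^2$ contribute $O(n^{-2})$ to any sum of the above form.

\medskip\noindent\textbf{Applying the local--global principle.}
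Put $m:=(\log n)^3$. Call a dominant type \emph{frequent} in $x$ if it occurs at $C$ or more places of $S\setminus S_0$ of degree at least $m$, with $C$ as in Proposition~\ref{prop:many}. Call these places \emph{moving}, and let $S_1$ consist of the other places of $S$. Let $N(x)\subseteq N$ be the normal subgroup generated by the inertia groups of the frequent types. By the Burnside basis theorem, a global $x$ is geometric if and only if $x\bmod N(x)$ is geometric. This condition depends only on the restriction of $x$ to $S_1$.

Partition $\mathcal X_n$ by fixing $S_1$, the restriction of $x$ to $S_1$, and the multiset of moving components up to charts and conjugation. On each part, $w(x)$, $|S|$ and $N(x)$ are constant. The uniform measure on a part is a mixture of the distributions of Section~\ref{sn:many} for $N(x)$, conditioned on the places being distinct and outside $S_1$. Hypothesis (b) of Proposition~\ref{prop:many} holds, and $D\le cn$. If hypothesis (a) fails, both $\rho_G^*$ and $\rho^*_{G/N(x)}$ vanish on the part.

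For $|S|\le(\log n)^2$, the error $C^{|S|}(Dq^{-m})^{1/C}$ decays faster than any power of $n$, and so does the probability that two places coincide. By \eqref{eq:crude},
\[
\sum_{x\in\mathcal X_n}w(x)\rho_G^*(x)=\sum_{x\in\mathcal X_n}w(x)\rho^*_{G/N(x)}(x)+O(n^{-2}).
\]

\medskip\noindent\textbf{Tuples with a missing type.}
If all dominant types are frequent, then $N(x)=N$. So let $\mathcal T$ be a proper subset of the dominant types, and let $N_1$ be a normal subgroup containing the inertia groups of the types in $\mathcal T$. It remains to bound $\sum w(x)\rho^*_{G/N_1}(x)$, over the tuples whose set of frequent types is $\mathcal T$.

The restriction of $x$ to $S_1$ determines at most one geometric $\psi:\Gamma_F\to G/N_1$, with $D_\psi\le cn$. For this $\psi$, we sum over the moving components using \eqref{eq:cheb}. We then sum over the components on $S_1$ using \eqref{eq:LW} and \eqref{eq:nondom}, forgetting that they must be global. Among these, at most $c$ are dominant of degree at least $m$. The result is at most the coefficient of $T^n$ in
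\[
\Pi(T):=c\,\exp\bigl(\Lambda_1(T)+\Lambda_2(T)\bigr)\,\Bigl(1+c\sum_{j\le n}\frac{T^j}j\Bigr)^c,
\]
where we take $c$ to be an integer, and
\[
\Lambda_1:=\sum_{\tau\in\mathcal T}\ \sum_{m\le d\le n}\Bigl(\frac{\bar\nu_{\tau,d}}d+cnq^{-d/2}\Bigr)T^{d\,h(\tau)},\qquad
\Lambda_2:=c\sum_{j\le cm}\frac{T^j}j+c\sum_{j\ge1}q^{-\epsilon j}T^j .
\]
The $j$-th coefficients of $\Lambda_1$ and $\Lambda_2$ are $O(1/j)$. So $T\Pi'(T)$ is bounded coefficientwise by $c\,\Pi(T)/(1-T)$, and therefore $[T^n]\Pi\le c\,\Pi(1)/n$.

The sum $\sum_{d\le n}\bar\nu_{\tau,d}/d$ equals $\log n$ times the number of Frobenius orbits in $\Omega_\tau/G$, up to $O(1)$. Since $\mathcal T$ omits a dominant type, $\Lambda_1(1)\le(b-1)\log n+c$. Also $\Lambda_2(1)\le c\log\log n$. Hence $[T^n]\Pi\le c\,n^{b-2}(\log n)^c$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uncond}]
Geometric homomorphisms onto $G$ exist: choose one onto the Frattini quotient by Artin--Schreier theory, and lift it using $\mathrm{cd}_p\,\Gamma_F\le1$.

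For (a), let $h$ be the discriminant exponent on types with last jump at most $v$, and $\infty$ on the others. It takes finitely many values, so \eqref{L} holds with $a'=0$.

For (b), take $h=|G|\cdot\lj$. Let $A$ be an elementary abelian subgroup of rank $r$. The Artin--Schreier classes $\xi/t$, with $0\ne\xi\in A\otimes\overline\F_q$, form a family of dimension $r$ with last jump $1$. So $a\ge(r+1)/|G|$.

On the other hand, $\Gamma_{K_d}$ has at most $p\,q^{d((1-1/p)v+1)}$ characters to $\F_p$ with last jump at most $v$. Two lifts through a central extension by $\F_p$, both with last jump at most $v$, differ by such a character. So at most
\[
\bigl(p\,q^{d((1-1/p)v+1)}\bigr)^{\log_p|G|}
\]
homomorphisms to $G$ have last jump at most $v$. This gives \eqref{L}.

Finally, a Sylow $p$-subgroup of $\mathfrak S_n$ contains an elementary abelian subgroup of rank $r=\lfloor n/p\rfloor$, and has $\log_p|G|\le rp/(p-1)$. The unitriangular group of size $n$ over $\F_{2^f}$ contains one of rank $f\lfloor n^2/4\rfloor$, and has $\log_2|G|=fn(n-1)/2$. Both satisfy the required inequality.
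\end{proof}

\end{document}
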